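\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\lal}{\langle}
\newcommand{\ral}{\rangle}
\newcommand{\bl}{\mathbf L}
\newcommand{\bp}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}

\title[Blow-up for the Vlasov-Fokker-Planck equation with local alignment]{Finite-time blow-up for the Vlasov-Fokker-Planck equation with density-dependent local alignment forces}
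\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Vlasov-Fokker-Planck equation with local alignment and collision frequency $\rho^\alpha$. The case $\alpha=0$ is the local Motsch-Tadmor model with noise, and $\alpha=1$ is the local Cucker-Smale model with density-dependent diffusion. We prove that global regularity fails for $\alpha=1$, and for every $\alpha$ above a number smaller than one. The initial data are smooth local Maxwellians which equal the global Maxwellian outside a small ball and are arbitrarily close to it in relative entropy. The solution becomes unbounded at one point in finite time, at an exact self-similar rate, while the bulk velocity stays bounded. The proof combines weighted macro-micro energy estimates with the construction, without computer assistance, of a smooth self-similar implosion of the isothermal Euler equations.
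\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the formation of singularities in a kinetic model of flocking with noise. Let $\Omega$ be $\R^3$ or $\T^3$, and let $F=F(x,v,t)\ge0$ be the distribution of agents in $\Omega\times\R^3$. For $\alpha\geq0$ we consider
\begin{equation}\label{eq}
\pa_tF+v\cdot\nabla_xF=\rho_F^\alpha\,\nabla_v\cdot\big(\nabla_vF+(v-u_F)F\big),\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
\rho_F:=\int_{\R^3}F\,dv,\qquad \rho_Fu_F:=\int_{\R^3}vF\,dv.
\]
The equation conserves mass and momentum and dissipates the free energy. It is the constant-temperature version of the nonlinear Fokker-Planck equations listed by Villani \cite{Vill}. The question addressed here is whether its smooth solutions stay smooth.

Two values of $\alpha$ come from agent-based dynamics. Suppose that the $i$-th of $n$ agents is accelerated by $S_i^{-1}\sum_j\psi(x_i-x_j)(v_j-v_i)$. Motsch and Tadmor \cite{MT} take $S_i=\sum_j\psi(x_i-x_j)$. Adding noise and letting $n\to\infty$ and $\psi\to\delta_0$ leads formally to $\alpha=0$. Cucker and Smale \cite{CS} take $S_i=n$. With the density-dependent noise of Duan, Fornasier and Toscani \cite{DFT}, the same limit gives $\alpha=1$, and the collision operator is then quadratic in $F$.

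The known regularity results for these models are positive. Global classical solutions near the Maxwellian were obtained in \cite{DFT} for the nonlocal Cucker-Smale model, and by Choi \cite{Choi} for \eqref{eq} with $\alpha=0$. For weak solutions with large data and constant collision frequency see \cite{CHY,KMT}, and for the isothermal Euler limit see \cite{KMT3}. Shvydkoy \cite{Shv} proved that, for a smooth weight $\psi$ which is positive near the origin, the nonlocal Cucker-Smale model on the torus has global smooth solutions for large data. If $u_F$ is deleted from \eqref{eq}, large data lying between two Maxwellians also give global smooth solutions for $0\le\alpha\le1$; see \cite{AZ,IM}. We show that the local model with alignment behaves differently.

We fix some notation. Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\lal y\ral=(1+|y|^2)^{1/2}$, and let $B_R$ be the ball of radius $R$ centered at the origin. We write $\nabla=\nabla_x$, denote by $\nabla^j$ the full tensor of derivatives of order $j$, and sum over repeated indices. The relation $A\approx B$ means that $A/B$ lies between two positive constants. A \emph{classical solution} on $[0,T)$ is a solution $F=M+\sqrt Mf\ge0$ such that $\lal v\ral^sf\in C([0,T);H^s(\Omega\times\R^3))$ for every $s$, and $\rho_F$ has a positive lower bound on compact time intervals.

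\begin{theorem}\label{main}
There are $\kappa\in(1.01,1.09)$ and smooth radial profiles $\Phi:\R^3\to\R$, $U:\R^3\to\R^3$ with the following property. Let $\alpha>1/\kappa$, for instance $\alpha=1$, and let $\varepsilon>0$. Then there exist $T\in(0,\varepsilon)$ and initial data
\[
F_0=\rho_0(x)M(v-u_0(x))=M+\sqrt Mf_0,\qquad(\rho_0-1,u_0)\in C_c^\infty(B_\varepsilon),\qquad\|f_0\|_{L^2}\le\varepsilon,
\]
for which \eqref{eq} has a unique classical solution $F$ on $[0,T)$, and this solution blows up at time $T$. More precisely, $\rho_F\ge1/2$ and $u_F$ is bounded on $\Omega\times[0,T)$, while
\[
\rho_F(x,t)\approx(T-t+|x|)^{-\kappa}\quad\text{for $x$ near $0$},\qquad\liminf_{t\to T}\,(T-t)^\kappa\|F(t)\|_{L^\infty}>0.
\]
Moreover, as $t\to T$,
\[
(T-t)^\kappa F\big((T-t)y,v,t\big)\to e^{\Phi(y)}M(v-U(y))\quad\text{in }L^1_v,\text{ locally uniformly in }y.
\]
\end{theorem}

\begin{remark}
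The relative entropy of $F_0$ with respect to $M$ is at most $\|f_0\|_{L^2}^2$. Thus, for $\alpha=1$, no global existence theorem like those of \cite{Choi,DFT} can hold under smallness of the entropy or of the $L^2$-norm alone. For $\alpha=0$ the maximum principle gives $\|F(t)\|_{L^\infty}\le e^{3t}\|F_0\|_{L^\infty}$, so the Motsch-Tadmor normalization rules out this singularity.
\end{remark}

\begin{remark}
Multiplying $F$ by a Maxwellian in additional velocity variables gives blow-up on $\T^d$ for every $d\ge3$. We make no claim for $d\le2$ or $\alpha\le1/\kappa$. We also do not claim that the blow-up is generic, since finitely many parameters in the data have to be tuned.
\end{remark}

The idea of lifting an Euler implosion to a kinetic equation was first carried out by Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG+} for the Landau equation, and then by Jiang, Shao, Wei, Zhang and Zhou \cite{JSW+} for the cut-off Boltzmann equation. Both results need very hard potentials, with exponent in $(\sqrt3,2]$, and \cite{GHS} describes obstructions below this range. In \eqref{eq} the collision frequency does not grow with the velocity at all, and the distribution function itself becomes unbounded.

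The mechanism is as follows. If the density is of size $r^{-\kappa}$ at distance $r$ from a space-time point, the local Knudsen number is $r^{\alpha\kappa-1}$. For $\alpha=1$ we therefore need an isothermal implosion with $\kappa>1$, and it must be smooth across the sonic cone. Unbounded isothermal similarity flows were found by Jenssen and Tsikkou \cite{JT}. The smooth implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} and of Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} have adiabatic exponent greater than one. We construct a smooth isothermal profile with $\kappa>1$. As in those two works, we shoot between consecutive resonances at the sonic point. The continuation beyond that point comes from a positivity property of Taylor remainders.

To pass to \eqref{eq}, we use the damping of high derivatives and the finite-dimensionality of the unstable space, in the spirit of \cite{BCG+,BCG,CGSS,MRRS}, together with one Chapman-Enskog corrector. This gives a bounded right inverse for the linearized equation up to the singular time, and the solution follows by contraction.

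Section \ref{s2} introduces the profile, the moving frame and the weighted norms. Section \ref{s3} treats solvability, uniqueness and regularity before the singular time. Section \ref{s4} contains the estimates which are uniform up to that time, and Section \ref{s5} proves Theorem \ref{main}. The profile is constructed in Appendix \ref{app}.

\section{Preliminaries}\label{s2}

\subsection{Coercivity and the moving frame}
Let $\cH=L^2(\R^3;M(w)dw)$, with inner product $\lal\cdot,\cdot\ral$ and norm $|\cdot|$. Set
\[
A=\nabla_w,\qquad A^*=w-\nabla_w,\qquad\cN=A^*\cdot A,\qquad|g|_+^2=|g|^2+|Ag|^2.
\]
Let $\cH_+$ be the space with norm $|\cdot|_+$, and let $\cH_-$ be its dual, with norm $|\cdot|_-$. The operators $A_i$, $A_i^*$ and $w_i$ are bounded from $\cH_+$ to $\cH$ and from $\cH$ to $\cH_-$. We write
\[
z^g=(a,b)=(\lal g,1\ral,\lal g,w\ral),\qquad\bp g=a+b\cdot w,\qquad g^\perp=g-\bp g,\qquad\bl g=\cN g^\perp.
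\]
Since $\cN$ acts as multiplication by $n$ on Hermite polynomials of degree $n$,
\begin{equation}\label{coer}
\lal\bl g,g\ral\ge\tfrac23|g^\perp|_+^2.
\end{equation}
For $z=(a,b)\in\R^4$ define
\[
\Gamma(z,h)=(-a\cN h+b\cdot A^*h)^\perp,\qquad\Psi(z)=\big((1+a)^\alpha-1,\,(1+a)^{\alpha-1}b\big).
\]
Then $\Gamma$ is bilinear and $|\Gamma(z,h)|_-\le C|z||h|_+$.

Given smooth fields $\bar\rho=e^\phi$ and $\bar u$, put $\Lambda=\bar\rho^\alpha$, $D_t=\pa_t+\bar u\cdot\nabla$, and
\begin{equation}\label{frame}
F=\bar\rho\,M(w)\big(1+h(x,w,t)\big),\qquad w=v-\bar u(x,t).
\end{equation}
If $z^h=(a,b)$, then $\rho_F=\bar\rho(1+a)$ and $u_F=\bar u+b/(1+a)$. The right side of \eqref{eq} equals
\[
\bar\rho M\Lambda(1+a)^\alpha\Big(-\cN h+\frac b{1+a}\cdot A^*(1+h)\Big),
\]
and the last bracket is annihilated by $\bp$. Hence \eqref{eq} is equivalent to
\begin{equation}\label{heq}
\cT(1+h)+\Lambda\bl h=\Lambda\Gamma(\Psi(z^h),h),
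\end{equation}
where
\[
\cT=D_t+w\cdot\nabla+\cB,\qquad\cB=D_t\phi+w\cdot\nabla\phi+(D_t\bar u_i+w\cdot\nabla\bar u_i)A_i^*.
\]
In particular,
\begin{equation}\label{T1}
\cT1=e+(w_iw_j-\delta_{ij})\pa_j\bar u_i,\qquad e=D_t\phi+\nabla\cdot\bar u+(D_t\bar u+\nabla\phi)\cdot w.
\end{equation}
The isothermal Euler equations for $(\bar\rho,\bar u)$ are the condition $e=0$.

\subsection{The imploding profile}
\begin{proposition}\label{profile}
There are $\kappa\in(1.01,1.09)$, $\theta\in(0,1)$, a smooth radial function $\Phi$ and a smooth radial vector field $U$ on $\R^3$ such that
\begin{equation}\label{prof}
\kappa+(y+U)\cdot\nabla\Phi+\nabla\cdot U=0,\qquad(y+U)\cdot\nabla U+\nabla\Phi=0.
\end{equation}
The symmetric matrix $\nabla U$ satisfies $I+\nabla U\ge\theta I$, and
\[
|\nabla^jU|+\big|\nabla^j(\Phi+\kappa\log\lal y\ral)\big|\le C_j\lal y\ral^{-j}\qquad\text{for all }j\ge0.
\]
\end{proposition}

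The proof is given in Appendix \ref{app}. From now on time runs over $[-T,0)$, and
\[
\delta:=\alpha\kappa-1>0,\qquad y=x/|t|,\qquad s=-\log|t|.
\]
The fields $\rho_E=|t|^{-\kappa}e^{\Phi(y)}$ and $u_E=U(y)$ solve the isothermal Euler equations, and $\rho_E\approx(|t|+|x|)^{-\kappa}$. The spatial derivatives of $u_E$ and $\log\rho_E$ of order $j\ge1$ are $O((|t|+|x|)^{-j})$. By the Euler equations the same is true of all space-time derivatives.

In the variables $(y,s)$, the linearized Euler operator acts on $z=(a,b)$ by
\[
\mathcal Az=(y+U)\cdot\nabla z+\big(\nabla\cdot b+b\cdot\nabla\Phi,\ \nabla a+b\cdot\nabla U\big).
\]

\begin{lemma}\label{dich}
There is $k_0$, depending only on the profile and on $\delta$, with the following property. For $k\ge k_0$ and $L\ge1/\theta$ there are $\sigma\in(\delta/2,\delta)$, a finite-rank projection $\Pi$ on $H^k(B_L;\R^4)$, and a space $V\subset C_c^\infty(B_{2L};\R^4)$ with $\dim V=\operatorname{rank}\Pi$, for which the following holds. Let $z$ be continuous with values in $H^k(B_L)$ and solve
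\[
\pa_sz+\mathcal Az=g\quad\text{in }B_L\times(s_0,s_1),\qquad z(s_0)=\zeta|_{B_L},\quad\zeta\in V.
\]
Assume either that $s_1<\infty$ and $\Pi z(s_1)=0$, or that $s_1=\infty$ and $e^{\sigma s}\|z\|_{H^k}$ is bounded. Then, for any fixed norm on $V$,
\[
e^{2\sigma s_0}|\zeta|^2+\int_{s_0}^{s_1}e^{2\sigma s}\|z\|_{H^k}^2\,ds\le C\int_{s_0}^{s_1}e^{2\sigma s}\|g\|_{H^k}^2\,ds,
\]
with $C$ independent of $s_0$ and $s_1$.
\end{lemma}

\begin{proof}
The system is symmetric hyperbolic. On $\pa B_L$, with outer normal $n$, we have $(y+U)\cdot n\ge\theta L\ge1$. So the boundary term $-\frac12\int((y+U)\cdot n|z|^2+2ab\cdot n)$ in the energy identity is nonpositive, and solutions in $B_L$ are determined by their data in $B_L$. Extending the data and the coefficients, solving in $\R^3$ and restricting, we obtain a strongly continuous semigroup $S(s)$ on $H^k(B_L)$. Duhamel's formula holds for it.

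Let $g=0$. Commuting $\nabla^k$ with $(y+U)\cdot\nabla$ and using $I+\nabla U\ge\theta I$ gives
\[
\frac12\frac d{ds}\|\nabla^kz\|_{L^2}^2\le(C_0-\theta k)\|\nabla^kz\|_{L^2}^2+C_{k,L}\|z\|_{H^{k-1}}\|\nabla^kz\|_{L^2},
\]
where $C_0$ depends only on the profile. Take $\theta k_0\ge C_0+\delta+1$ and use $\|\nabla^k\cdot\|_{L^2}+\|\cdot\|_{L^2}$ as the norm of $H^k$. Interpolation and the $L^2$-estimate yield
\[
\|S(n)z\|_{H^k}\le e^{-\delta n}\|z\|_{H^k}+C_n\|z\|_{L^2},\qquad n\in\mathbb N.
\]
By Hennion's theorem \cite{Hen}, such an inequality and the compactness of $H^k(B_L)\subset L^2(B_L)$ imply that the essential spectral radius of $S(1)$ is at most $e^{-\delta}$.

Choose $\sigma\in(\delta/2,\delta)$ so that the circle of radius $e^{-\sigma}$ misses the spectrum of $S(1)$. Let $\Pi$ be the Riesz projection for the part of the spectrum outside this circle. It is real, has finite rank and commutes with $S(s)$. The semigroup extends to a group on its range, and for some $\eta>0$,
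\[
\|S(s)(I-\Pi)\|\le Ce^{-(\sigma+\eta)s},\qquad\|S(-s)\Pi\|\le Ce^{(\sigma-\eta)s},\qquad s\ge0.
\]
By density we can choose $V$ so that $\zeta\mapsto\Pi(\zeta|_{B_L})$ is an isomorphism onto the range of $\Pi$.

Under either assumption, $\Pi z(s)=-\int_s^{s_1}S(s-s')\Pi g(s')\,ds'$. The Cauchy-Schwarz and Young inequalities then bound $\zeta$ and $\Pi z$. The forward Duhamel formula bounds $(I-\Pi)z$.
\end{proof}

\subsection{Technical lemmas}
We shall fix, in this order, large numbers $B,m,K,L$, the exponent $\sigma$ of Lemma \ref{dich} with $k=m-1$, a small radius $\lambda$, and a small time $T\le\lambda/(2L)$. Constants denoted by $C$ may depend on all these parameters except $T$. Constants denoted by $C_*$ are also independent of $\lambda$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. The background fields and the weight are
\begin{gather*}
\bar u=\chi(x/\lambda)u_E,\qquad\phi=\chi(x/2\lambda)\log\rho_E,\\
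r=\chi(x/\lambda)\big(B|t|+\sqrt{t^2+|x|^2}\big)+\big(1-\chi(x/\lambda)\big)\lambda.
\end{gather*}
For small $\lambda$ we have $1\le\bar\rho\le\rho_E$ in $B_{4\lambda}$, and $(\bar\rho,\bar u)=(1,0)$ outside $B_{4\lambda}$. The error $e$ is supported in $\lambda\le|x|\le4\lambda$, and its derivatives are bounded uniformly in $T$. Moreover
\begin{equation}\label{symb}
\Lambda\approx r^{-1-\delta},\qquad|\nabla_{x,t}^j(\phi,\bar u)|\le Cr^{-j}\quad(j\ge1).
\end{equation}
The velocity is cut off inside the region where the density is still large. Therefore
\begin{equation}\label{knud}
r^{-1}\one_{|x|\le2\lambda}+|\nabla\bar u|\le C_*\lambda^\delta\Lambda.
\end{equation}
For $\eta\in\R$ and a fixed time, set
\[
\|g\|_\eta^2=\sum_{j=0}^m\int_\Omega r^{2(j-\eta)-3}|\nabla^jg|^2\,dx.
\]
The norms $\|g\|_{\eta,\pm}$ are defined in the same way with $|\cdot|_\pm$.

\begin{lemma}\label{sob}
Let $m\ge3$. The following estimates hold uniformly in $t$, for functions with values in any Hilbert space.

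(i) $|\nabla^jg|\le Cr^{\eta-j}\|g\|_\eta$ for $j\le m-2$, and $\|g\|_{\eta'}\le C\|g\|_\eta$ for $\eta'\le\eta$.

(ii) $\|gh\|_{\eta+\eta'}\le C\|g\|_\eta\|h\|_{\eta'}$ for any bounded bilinear product.

(iii) For $0<j<m$ and $\epsilon>0$, the $j$-th term of $\|g\|_\eta^2$ is at most $\epsilon$ times the $m$-th term plus $C_\epsilon$ times the zeroth term.

(iv) If $\mathcal F$ is analytic near $0\in\R^4$, $\mathcal F(0)=0$, and $\|z\|_\sigma,\|z'\|_\sigma$ are small, then
\[
\|\mathcal F(z)-\mathcal F(z')\|_\sigma\le C\big(|\mathcal F'(0)|+\|z\|_\sigma+\|z'\|_\sigma\big)\|z-z'\|_\sigma.
\]
\end{lemma}

\begin{proof}
The weight $r$ is bounded and uniformly Lipschitz, so it is comparable to $r(x)$ on a ball of radius $c\,r(x)$ around $x$. The rescaled Sobolev inequality on that ball gives (i). The rescaled interpolation inequality, integrated over the centers, gives (iii). In each term of the Leibniz formula one factor carries at most $m-2$ derivatives, so (i) implies (ii). Since $\sigma>0$, (i) and (ii) show that $\|\cdot\|_\sigma$ is an algebra norm up to a constant. Then (iv) follows by expanding $\mathcal F$ in a power series.
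\end{proof}

\section{Local existence and uniqueness}\label{s3}

In this section $J=[t_0,t_1]$ is compact, $k\ge3$, and constants may depend on $J$. Let
\[
\cX^k(J)=C(J;H^k(\Omega;\cH))\cap L^2(J;H^k(\Omega;\cH_+)).
\]

\begin{lemma}\label{lin}
Let $p(x,t)$ be a smooth vector field, bounded with all its derivatives. Let $\cQ(x,t)$ be a finite sum of fixed bounded operators $\cH_+\to\cH_-$ with scalar coefficients in $\R+L^\infty(J;H^k)$. Assume that $\lal\cQ g,g\ral\ge c|g|_+^2-C|g|^2$. Then
\[
\pa_tg+(p+w)\cdot\nabla g+\cQ g=S,\qquad g(t_0)=g_0,
\]
has a unique solution in $\cX^k(J)$, and
\[
\|g\|_{\cX^k(J)}\le C\big(\|g_0\|_{H^k(\cH)}+\|S\|_{L^2(J;H^k(\cH_-))}\big).
\]
\end{lemma}

\begin{proof}
Projecting on Hermite polynomials of bounded degree gives a symmetric hyperbolic system. The $L^2$-estimate for it follows from the coercivity of $\cQ$. For $j\le k$, the commutator $[\nabla^j,\cQ]g$ is bounded in $L^2(\Omega;\cH_-)$ by
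\[
C\|g\|_{H^{k-1}(\cH_+)}\le\epsilon\|g\|_{H^k(\cH_+)}+C_\epsilon\|g\|_{L^2(\cH_+)}.
\]
Thus the stated bound holds uniformly in the degree, and a weak limit solves the equation. Mollification in $x$ commutes with $w\cdot\nabla$. Together with Friedrichs' commutator lemma, it justifies the energy identities for the limit. These give continuity in time and uniqueness.
\end{proof}

By \eqref{coer} and \eqref{knud}, the lemma applies to $\cT+\Lambda\bl$ on compact subintervals of $[-T,0)$ if $\lambda$ is small. Indeed, the only part of $\cB$ of second order in $(A,A^*)$ is $\pa_j\bar u_i\,w_jA_i^*$.

\begin{proposition}\label{reg}
Let $J\subset[-T,0)$, and let $F$ be a solution of \eqref{eq} of the form \eqref{frame}, with $h\in\cX^k(J)$ and $\inf\rho_F>0$. Suppose that $F(t_0)=\rho_0M(v-u_0)$ with $(\rho_0-1,u_0)\in C_c^\infty$. Then $F$ is a classical solution, and it is the only one with these data.
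\end{proposition}

\begin{proof}
We first return to the fixed frame $w=v$. For $F=M(1+g)$, equation \eqref{eq} reads
\begin{equation}\label{geq}
\pa_tg+v\cdot\nabla g+\rho_F^\alpha(\cN-u_F\cdot A^*)g=\rho_F^\alpha u_F\cdot v.
\end{equation}
Freeze the coefficients, noting that $(\rho_F-1,u_F)\in C(J;H^k)$. Let $\tilde g\in\cX^k$ be the solution from Lemma \ref{lin} with data $F(t_0)/M-1$. The difference $Z=F-M(1+\tilde g)$ lies in $L^2(J;H^1(\Omega\times\R^3))$ with every polynomial weight in $v$. It solves the linear Fokker-Planck equation with the same coefficients and zero data, so $\frac d{dt}\|Z\|_{L^2}^2\le3\|\rho_F^\alpha\|_{L^\infty}\|Z\|_{L^2}^2$. Hence $Z=0$ and $g\in\cX^k$.

Now let $g_1,g_2\in\cX^k$ solve the nonlinear equation \eqref{geq}, with densities bounded below. Their difference solves the linear equation with the coefficients of $g_1$. The source is bounded in $H^k(\cH_-)$ by $C(1+\|g_2\|_{H^k(\cH_+)})\|g_1-g_2\|_{H^k(\cH)}$. Lemma \ref{lin} and Gr\"onwall's inequality give
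\[
\|g_1-g_2\|_{\cX^k}\le C\|(g_1-g_2)(t_0)\|_{H^k(\cH)}.
\]
This proves uniqueness. Applied to $g$ and its spatial translates, it bounds $g$ in $L^\infty(J;H^{k+1}(\cH))$. Lemma \ref{lin} then gives $g\in\cX^{k+1}$, and by induction $g\in\cX^n$ for all $n$.

For the velocity variable, repeat the Hermite approximation of the linear equation \eqref{geq} and test with $(1+\cN)^l\nabla^jg$. The transport term is bounded by
\[
C\big|(1+\cN)^{l/2}\nabla^{j+1}g\big|\,\big|(1+\cN)^{(l+1)/2}\nabla^jg\big|.
\]
The second factor is controlled by the dissipation at level $l$, and the first by the dissipation at level $l-1$. By induction, $(1+\cN)^{l/2}g\in L^\infty(J;H^n(\cH))$ for all $l,n$. This is the required regularity of $f=\sqrt Mg$, with continuity in time supplied by the equation. Finally, $F\ge0$ by the maximum principle.
\end{proof}

\section{A priori estimates}\label{s4}

We now study the linear equation
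\begin{equation}\label{feq}
\cT f+\Lambda\bl f=S
\end{equation}
up to the singular time. In this section and the next, $f$ denotes a perturbation in the moving frame. For $-T<t_1\le0$ let
\begin{align*}
\|f\|_{X(t_1)}^2&=\sup_{-T\le t<t_1}\|f\|_\sigma^2+\int_{-T}^{t_1}\Big(\|f\|_{\sigma+\frac12}^2+\|f^\perp\|_{\sigma+\frac{1+\delta}2,+}^2\Big)dt,\\
\|S\|_Y^2&=\int_{-T}^0\Big(\|\bp S\|_{\sigma-\frac12}^2+\|S^\perp\|_{\sigma-\frac{1+\delta}2,-}^2\Big)dt.
\end{align*}
Let $X$ be the Banach space of functions which belong to $\cX^m([-T,t_1])$ for all $t_1<0$ and have finite norm $\|\cdot\|_X:=\|\cdot\|_{X(0)}$.

\subsection{Energy estimates}
The first estimate controls the whole solution by its macroscopic part in a cone.

\begin{lemma}\label{energy}
There are $B$, $m\geq k_0+1$, $K$ and $L\ge1/\theta$, independent of $\sigma\in(\delta/2,\delta)$, such that the following holds for small $\lambda$. Every solution $f\in\cX^m([-T,t_1])$ of \eqref{feq}, with $t_1<0$, satisfies
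\[
\|f\|_{X(t_1)}^2\le C\Big(\|f(-T)\|_\sigma^2+\|S\|_Y^2+\int_{-T}^{t_1}\cG_{\rm loc}\,dt\Big),
\]
where $\cG_{\rm loc}=|t|^{-2\sigma-4}\int_{|x|\le L|t|}|\bp f|^2\,dx$ and $C$ is independent of $T$ and $t_1$.
\end{lemma}

\begin{proof}
Put $\beta=\sigma+3/2$, $\omega_0=r^{-\beta}e^{K|t|/r}$, and $\omega_j=r^{j-\beta}$ for $1\le j\le m$. Note that $\omega_0\approx r^{-\beta}$. Define
\[
\cE_j=\int\omega_j^2|\nabla^jf|^2,\qquad\cG_j=\int\omega_j^2r^{-1}|\nabla^jf|^2,\qquad\cD_j=\int\omega_j^2\Lambda|\nabla^jf^\perp|_+^2,
\]
and let $\cS(t)$ be the integrand of $\|S\|_Y^2$. Apply $\nabla^j$ to \eqref{feq} and test with $\omega_j^2\nabla^jf$. We obtain
\begin{equation}\label{ej}
\frac12\cE_j'+\frac23\cD_j\le\int\omega_j^2\,q_j(\nabla^jf)\,dx+C\Big(\cS+\sum_{i<j}(\cG_i+\cD_i)\Big)^{1/2}(\cG_j+\cD_j)^{1/2}.
\end{equation}
Here, for a symmetric tensor $g$ of order $j$, with $*$ standing for the remaining indices,
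\[
q_j(g)=\Big\lal\Big((D_t+w\cdot\nabla)\log\omega_j+\tfrac12\nabla\cdot\bar u-\cB\Big)g,g\Big\ral-j\,\pa_i\bar u_l\lal g_{l*},g_{i*}\ral.
\]
To see \eqref{ej}, note that by \eqref{symb} the other commutators with $\cT$ contribute at most $C\sum_{i<j}\int\omega_i\omega_jr^{-1}|\nabla^if|_+|\nabla^jf|_+$, and that $r^{-1}|g|_+^2\le C(r^{-1}|g|^2+\Lambda|g^\perp|_+^2)$. The commutator with $\Lambda\bl$ involves only $f^\perp$ and contributes at most $C\sum_{i<j}\cD_i^{1/2}\cD_j^{1/2}$.

\smallskip\noindent$\diamond$ \emph{Macroscopic part in $|x|\le\lambda$.} In this region $\pa_tr\le-B$, $|\nabla r|\le1$, and
\[
-r\nabla\bar u=-(B+\lal y\ral)\nabla U\le\big((1-\theta)B+C_1\big)I,\qquad C_1:=\sup\lal y\ral|\nabla U|.
\]
If $g=\bp g$, then $|\lal(w\cdot\nabla r)g,g\ral|\le|g|^2$. For such $g$ and $m\ge\beta$ we therefore have
\begin{align*}
r\,q_m(g)&\le\big[m(-\theta B+C_1+\|U\|_{L^\infty}+1)+C_2\big]|g|^2,\\
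r\,q_0(g)&\le\big[C_2-K+C_2K|t|/r\big]|g|^2,
\end{align*}
where $C_2$ depends only on the profile, $\delta$ and $B$. Choose $B$ with $\theta B\ge C_1+\|U\|_{L^\infty}+2$. Then choose
\[
m\ge\max\{C_2+2,\ k_0+1,\ \delta+3\},\qquad K=C_2+3,\qquad L=\max\{C_2K,1/\theta\}.
\]
The first bracket is now at most $-2$. The second is at most $-2$ when $|x|\ge L|t|$.

\smallskip\noindent$\diamond$ \emph{Remaining terms.} For general $g$ and $|x|\le\lambda$,
\[
|q_j(g)-q_j(\bp g)|\le r^{-1}|\bp g|^2+C_*r^{-1}|g^\perp|_+^2.
\]
For $|x|>\lambda$ we have $|q_j(g)|\le C_*|\nabla\bar u||g|_+^2+C|g||g|_+$ and $1\le\Lambda\le C$. By \eqref{knud}, for small $\lambda$ it follows that everywhere
\[
q_j(g)\le\frac16\Lambda|g^\perp|_+^2+C|g|^2+\frac1r\begin{cases}-|g|^2,&j=m,\\ C|g|^2,&0<j<m,\\-|g|^2+C\one_{|x|\le L|t|}|\bp g|^2,&j=0.\end{cases}
\]

\smallskip\noindent$\diamond$ \emph{Summation.} Inserting this bound in \eqref{ej} and using Young's inequality, we find
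\begin{align*}
\cE_m'+\tfrac12(\cD_m+\cG_m)&\le C\Big(\cE_m+\cS+\sum_{i<m}(\cG_i+\cD_i)\Big),\\
\cE_j'+\tfrac12\cD_j&\le C\Big(\cE_j+\cS+\cG_j+\sum_{i<j}(\cG_i+\cD_i)\Big),\qquad0<j<m,\\
\cE_0'+\tfrac12(\cD_0+\cG_0)&\le C(\cE_0+\cS+\cG_{\rm loc}).
\end{align*}
Add to the first line successively larger multiples of the lines $j=m-1,\dots,1$, so as to absorb $\cD_{m-1},\dots,\cD_1$. By Lemma \ref{sob}(iii), the resulting multiples of $\cG_1,\dots,\cG_{m-1}$ are bounded by $\frac14\cG_m+C\cG_0$. A large multiple of the last line then absorbs $\cD_0$ and $\cG_0$. Gr\"onwall's inequality on an interval of length $T\le1$, and Lemma \ref{sob}(iii) once more, complete the proof.
\end{proof}

\subsection{Macro-micro decomposition}
We now fix $\sigma$, $\Pi$ and $V$ by Lemma \ref{dich} with $k=m-1$. For $|x|\le\lambda$ the Euler equations give $\cB=\nabla\phi\cdot A+\pa_j\bar u_i\,A_i^*w_j$. Let $z^f=(a,b)$ and $\Theta_{ij}=\lal f^\perp,w_iw_j-\delta_{ij}\ral$. Testing \eqref{feq} with $1$ and $w$, we get in this region
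\begin{equation}\label{macro}
\begin{aligned}
D_ta+\nabla\cdot b+b\cdot\nabla\phi&=\lal S,1\ral,\\
D_tb+\nabla a+b\cdot\nabla\bar u&=\lal S,w\ral-\nabla\cdot\Theta-\Theta\nabla\phi.
\end{aligned}
\end{equation}

\begin{proposition}\label{inverse}
Let $T$ be small. Suppose that $\|S\|_Y<\infty$, $\bp f^{\rm in}=0$ and $\|f^{\rm in}\|_\sigma<\infty$, the last norm being taken at $t=-T$. Then \eqref{feq} has a unique solution $f\in X$ such that
\begin{equation}\label{data}
f^\perp(-T)=f^{\rm in},\qquad z^f(x,-T)=\zeta(x/T)\quad\text{for some }\zeta\in V.
\end{equation}
It depends linearly on $(S,f^{\rm in})$, and $\|f\|_X\le C(\|S\|_Y+\|f^{\rm in}\|_\sigma)$ with $C$ independent of $T$.
\end{proposition}

\begin{proof}
For each $\zeta\in V$, Lemma \ref{lin} gives a solution on $[-T,0)$ with data \eqref{data}. Set $z(y,s)=z^f(x,t)$, $s_0=-\log T$ and $s_1=-\log|t_1|$. By \eqref{macro}, $\pa_sz+\mathcal Az=g$ in $B_L$, where $g$ is $|t|$ times the right side of \eqref{macro}. In the cone $|x|\le L|t|$ we have $r\approx|t|$ and $r^{-1}\le CT^\delta\Lambda$. Changing variables therefore gives
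\begin{gather*}
\int_{-T}^{t_1}\cG_{\rm loc}\,dt=\int_{s_0}^{s_1}e^{2\sigma s}\|z\|_{L^2(B_L)}^2\,ds,\qquad\|f(-T)\|_\sigma^2\le\|f^{\rm in}\|_\sigma^2+Ce^{2\sigma s_0}|\zeta|^2,\\
\int_{s_0}^{s_1}e^{2\sigma s}\|g\|_{H^{m-1}(B_L)}^2\,ds\le C\|S\|_Y^2+CT^\delta\|f\|_{X(t_1)}^2.
\end{gather*}
In the last estimate, the derivatives of $\Theta$ up to order $m$ are controlled by the dissipation of $f^\perp$.

Suppose that $t_1<0$ and $\Pi z(s_1)=0$, or that $t_1=0$ and $f\in X$. In the second case $e^{\sigma s}\|z\|_{H^{m-1}(B_L)}\le C\|f\|_X$. In both cases Lemmas \ref{dich} and \ref{energy} apply. For small $T$ we can absorb the term containing $T^\delta$, and we obtain
\begin{equation}\label{apriori}
T^{-\sigma}|\zeta|+\|f\|_{X(t_1)}\le C(\|S\|_Y+\|f^{\rm in}\|_\sigma).
\end{equation}
The case $t_1=0$ gives uniqueness, and hence linearity.

For existence, fix $t_1<0$. The map $\zeta\mapsto\Pi z(s_1)$ is affine between spaces of the same finite dimension. By \eqref{apriori} with zero data, its linear part is injective. So it has a zero $\zeta_{t_1}$, and these zeros are bounded by \eqref{apriori}. Let $\zeta$ be a limit point as $t_1\to0$. By continuous dependence on compact time intervals, the solution with parameter $\zeta$ satisfies \eqref{apriori} for every $t_1<0$.
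\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

\subsection{Existence and uniqueness}
Let $\ell=T^{1/(2+2\delta)}$, and take $T$ so small that $2\ell\le\lambda$. We remove the stress term in \eqref{T1} near the singular point by the corrector
\[
h_1=-\frac{\chi(x/\ell)}{2\Lambda}(w_iw_j-\delta_{ij})\pa_j\bar u_i.
\]
It satisfies $\bp h_1=0$ and $\bl h_1=2h_1$. For $h=h_1+f$, equation \eqref{heq} becomes
\begin{equation}\label{nl}
\cT f+\Lambda\bl f=S_0+\Lambda\Gamma(\Psi(z^f),h_1+f),
\end{equation}
where
\[
S_0=-e-\big(1-\chi(x/\ell)\big)(w_iw_j-\delta_{ij})\pa_j\bar u_i-\cT h_1.
\]
Set $\|h\|_Z^2=\int_{-T}^0\|h\|_{(1+\delta)/2,+}^2\,dt$.

\begin{lemma}\label{nonlin}
We have $\epsilon_T:=\|S_0\|_Y+\|h_1\|_Z+\|h_1(-T)\|_\sigma\to0$ as $T\to0$. Moreover,
\[
\|\Lambda\Gamma(z,h)\|_Y\le C\sup_t\|z\|_\sigma\,\|h\|_Z,\qquad\|f\|_Z\le C\|f\|_X.
\]
\end{lemma}

\begin{proof}
The corrector is a polynomial in $w$, supported in $|x|\le2\ell$. Since $\ell\ge T$, the space-time derivatives of order $j$ of its coefficients are $O(r^{\delta-j})$. Integrating over $|x|\le2\ell$ and $|t|\le T$, we get
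\[
\|\cT h_1\|_Y^2\le C\iint r^{2(\delta-\sigma)-4}\le C\ell^{2(\delta-\sigma)},\qquad\|h_1\|_Z^2\le C\iint r^{\delta-4}\le C\ell^\delta.
\]
In the same way $\|h_1(-T)\|_\sigma^2\le C\ell^{2(\delta-\sigma)}$. We also have $\|e\|_Y^2\le CT$. The middle term of $S_0$ is annihilated by $\bp$, so the square of its $Y$-norm is at most
\[
CT\int_{|x|\ge\ell}|x|^{\delta-2\sigma-4}\,dx\le CT\ell^{-1-\delta}=CT^{1/2}.
\]
Since $\sigma<\delta$, this proves the first claim.

Next, $\bp\Gamma=0$. By \eqref{symb} and Lemma \ref{sob}(ii),
\[
\|\Lambda\Gamma(z,h)\|_{\sigma-\frac{1+\delta}2,-}\le C\|\Gamma(z,h)\|_{\sigma+\frac{1+\delta}2,-}\le C\|z\|_\sigma\|h\|_{\frac{1+\delta}2,+}.
\]
Finally, $\sigma>\delta/2$ gives $\frac{1+\delta}2\le\sigma+\frac12$. Applying Lemma \ref{sob}(i) separately to $\bp f$ and $f^\perp$ yields $\|f\|_Z\le C\|f\|_X$.
\end{proof}

To make the initial datum a local Maxwellian, define
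\[
\mathcal R(a,b)=(1+a)\frac{M(w-b/(1+a))}{M(w)}-1-a-b\cdot w.
\]
This map is analytic near $0\in\R^4$ with values in $\cH$. It vanishes to second order, and $\bp\mathcal R=0$. For small $f\in X$, let $\mathcal M(f)$ be the solution given by Proposition \ref{inverse} for
\[
S=S_0+\Lambda\Gamma(\Psi(z^f),h_1+f),\qquad f^{\rm in}=-h_1(-T)+\mathcal R(z^f(-T)).
\]
By Lemmas \ref{sob}(iv) and \ref{nonlin},
\begin{gather*}
\|\mathcal M(0)\|_X\le C\epsilon_T,\\
\|\mathcal M(f)-\mathcal M(f')\|_X\le C(\epsilon_T+\|f\|_X+\|f'\|_X)\|f-f'\|_X,
\end{gather*}
with $C$ independent of $T$. For small $T$, $\mathcal M$ is thus a contraction of the ball of radius $2C\epsilon_T$ in $X$. Its fixed point $f$ solves \eqref{nl}.

Write $z^f=(a,b)$. By Lemma \ref{sob}(i), $|(a,b)|\le1/2$ for small $T$. The function $F$ defined by \eqref{frame} solves \eqref{eq} on $[-T,0)$, and
\begin{equation}\label{rho}
\tfrac12\bar\rho\le\rho_F\le\tfrac32\bar\rho,\qquad|u_F-\bar u|\le1.
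\end{equation}
At $t=-T$ we have $h=\bp f+\mathcal R(z^f)$ and $(a,b)=\zeta(x/T)\in C_c^\infty(B_\lambda)$. Hence
\[
F(-T)=\rho_0M(v-u_0),\qquad\rho_0=\bar\rho(1+a),\qquad u_0=\bar u+\frac b{1+a},
\]
and $(\rho_0-1,u_0)$ is smooth and supported in $\overline{B_{4\lambda}}$. By Proposition \ref{reg}, $F$ is the unique classical solution with these data. Furthermore, \eqref{rho} gives
\[
\|f_0\|_{L^2}^2=\int_\Omega\big(\rho_0^2e^{|u_0|^2}-2\rho_0+1\big)dx\le C_*\int_{B_{4\lambda}}|x|^{-2\kappa}dx\le C_*\lambda^{3-2\kappa}.
\]
Since $\kappa<3/2$, the conditions involving $\varepsilon$ hold if $\lambda$ is chosen small at the outset.

\subsection{Behavior at the singular time}
The bounds on $\rho_F$ and $u_F$ follow from \eqref{rho}, because $\bar\rho\ge1$ everywhere and $\bar\rho=\rho_E$ near the origin. Lemma \ref{sob}(i) and the bound on $h_1$ give $|h|\le Cr^\sigma$. Thus, for $|ty|\le\lambda$,
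\[
\int_{\R^3}\Big||t|^\kappa F(|t|y,v,t)-e^{\Phi(y)}M(v-U(y))\Big|\,dv\le Ce^{\Phi(y)}\big(|t|\lal y\ral\big)^\sigma.
\]
This is the self-similar convergence. Taking $y=0$ and integrating only over $|v|\le1$, we obtain $\liminf_{t\to0}|t|^\kappa\|F(t)\|_{L^\infty}>0$. A shift of time by $T$ completes the proof. \qed

\appendix
\section{Proof of Proposition \ref{profile}}\label{app}

The notation here is independent of Sections \ref{s3}--\ref{s5}. Let $y\ge0$ be the radius and $U(y)$ the radial velocity, and set $W=y+U$ and $\mu=2-\kappa$. Then \eqref{prof} is equivalent to $\Phi'=-W(W'-1)$ together with
\begin{equation}\label{W}
(1-W^2)W'=N:=1-W^2+\mu-2W/y.
\end{equation}
The sonic point is $y=2/\mu$, $W=1$. We use a parameter $\nu\in[7,8]$ and put
\[
c_1=\frac1{\nu-\sqrt\nu+1},\qquad\mu=2\sqrt\nu\,c_1.
\]
Then $4\nu c_1^2=\mu^2$ and $4(\nu+1)c_1=4+2\mu$. The functions $c_1$, $\mu$, $\nu c_1$ of $\nu$ are decreasing on $[7,8]$, and their values at the endpoints give
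\begin{equation}\label{num}
0.162<c_1<0.187,\qquad0.916<\mu<0.989,\qquad1.29<\nu c_1<1.31.
\end{equation}
In particular $\kappa\in(1.01,1.09)$.

Where $W$ is positive and increasing, we regard $N$ as a function of $\xi=1-W^2$. The quantity $q=W/y=(\mu+\xi-N)/2$ satisfies $dq/d\xi=-q(N-q\xi)/(2W^2N)$. This is the equation
\begin{equation}\label{N}
\begin{gathered}
NH+\xi(\mu+\xi)^2=0,\\
H:=4(1-\xi)N'+(2+\xi)N-(4+2\mu)+2(1-\mu)\xi-2\xi^2.
\end{gathered}
\end{equation}
Conversely, a solution of \eqref{N} with $q>0$ and $N/\xi>0$ gives a solution of \eqref{W} through $y=W/q$, and then $dy/dW=\xi/N$.

We shall use the Briot-Bouquet theorem \cite{Hille}. If $\mathcal F$ is analytic, $\mathcal F(0,u_0)=0$, and $\pa_u\mathcal F(0,u_0)$ is not a positive integer, then $\xi u'=\mathcal F(\xi,u)$ has a unique analytic solution with $u(0)=u_0$. This solution depends analytically on analytic parameters.

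\subsection{Taylor coefficients and remainders}
For a formal solution $N=\sum_{j\ge1}c_j\xi^j$ of \eqref{N}, the coefficients of $H$ are
\begin{gather*}
H_0=-4\nu c_1,\qquad H_1=8c_2-2c_1+2-2\mu,\qquad H_2=12c_3-6c_2+c_1-2,\\
H_a=4(a+1)c_{a+1}-(4a-2)c_a+c_{a-1}\qquad(a\ge3).
\end{gather*}
For an actual solution define the remainders
\[
R_1=N/\xi,\qquad R_{j+1}=(R_j-c_j)/\xi.
\]
Substitute $N=\sum_{i<j}c_i\xi^i+\xi^jR_j$ in \eqref{N}. The terms of degree less than $j$ cancel, and division by $\xi^j$ gives, for $j\ge2$,
\begin{equation}\label{R}
4(1-\xi)R_1\,\xi R_j'=\Big[4\nu c_1-\big(4j(1-\xi)+2\xi+\xi^2\big)R_1\Big]R_j-\Sigma_j,
\end{equation}
where
\begin{equation}\label{Sig}
\Sigma_j=\sum_{a=1}^{j-2}H_aR_{j-a}+\big[c_{j-2}-(4j-6-\xi)c_{j-1}\big]R_1+e_j.
\end{equation}
Here $c_0=0$, $e_2=2(1-\mu-\xi)R_1+2\mu+\xi$, $e_3=1-2R_1$, and $e_j=0$ for $j\ge4$. Let $\Sigma_j^0$ be the value of $\Sigma_j$ at $\xi=0$, $R_i=c_i$. The coefficients are determined by
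\begin{equation}\label{rec}
4c_1(\nu-j)c_j=\Sigma_j^0.
\end{equation}
Thus $c_1,\dots,c_6$ and $\Sigma_7^0$ are continuous on $[7,8]$, while $c_7$ and $\Sigma_8^0$ are continuous on $(7,8]$.

\begin{lemma}\label{coef}
We have $\Sigma_7^0>0$ for $\nu\in[7,8]$. For $\nu\in(7,8]$ the numbers $c_1,\dots,c_7$, $H_1,\dots,H_6$ and $\Sigma_8^0$ are positive, and
\[
H_1>18c_1,\qquad H_5\ge6c_6,\qquad H_6\ge17c_7.
\]
\end{lemma}

\begin{proof}
From \eqref{rec} with $j=2$,
\[
c_2=\frac\mu2\Big(1+\frac{3-\sqrt\nu}{2(\nu-2)}\Big).
\]
By \eqref{num}, $0.458<\mu/2<c_2<0.52$ and $H_1>2\mu+2-2c_1>3.45>18c_1$. Next,
\[
4c_1(\nu-3)c_3=(H_1-6c_1)c_2+(1-c_1)^2>2.32c_2+0.66>3.5c_2,
\]
while $4c_1(\nu-3)<3.3$. Hence $c_3>1.06c_2>0.48$, and $H_2\ge6c_3+c_1-2\ge2c_3$. For $a\ge3$, the inequalities $c_{a+1}\ge c_a>0$ and $c_{a-1}>0$ imply $H_a\ge6c_{a+1}$.

Let $4\le j\le7$, and suppose that $c_2\le\dots\le c_{j-1}$. Keeping the terms $a=1$ and $a=j-2$ in the sum in \eqref{Sig}, we get
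\[
\Sigma_j^0\ge\big[H_1+2c_2-(4j-6)c_1\big]c_{j-1}>4c_1(\nu-j)c_{j-1},
\]
because $H_1+2c_2>4.36>(4\nu-6)c_1$. By induction $\Sigma_7^0>0$, and $c_2\le\dots\le c_7$ if $\nu>7$.

Using $H_5\ge6c_6$ we find more precisely $\Sigma_7^0\ge(H_1+6c_2-22c_1)c_6>2c_6$. Since $4c_1(\nu-7)<1$, it follows that $c_7\ge2c_6$, and so $H_6\ge28c_7-22c_6\ge17c_7$. Finally, $\Sigma_8^0\ge(H_1+17c_2-26c_1)c_7>0$.
\end{proof}

When $R_1$ is bounded, \eqref{N} can be written as
\begin{equation}\label{R1}
(1-\xi)R_1\,\xi R_1'=(\nu c_1-R_1)(R_1-c_1)+O(\xi).
\end{equation}
This is a Briot-Bouquet equation at $R_1=c_1$, with exponent $\nu-1$. So for $\nu\in(7,8)$ there is an analytic solution $N_{\rm an}=\sum c_j\xi^j$ near $\xi=0$. By \eqref{rec} and Lemma \ref{coef}, $c_8<0$.

\subsection{From the origin to the sonic point}
In the variable $Y=y^2$, equation \eqref{W} reads
\[
2Y\frac{dq}{dY}=1-q+\frac{\mu-2q}{1-Yq^2}.
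\]
It has an analytic solution with $q(0)=(1+\mu)/3$, since the exponent is $-3/2$. For small $y>0$ the function $W=yq(y^2)$ lies in the region
\[
0<W<1,\qquad W>\mu y/2,\qquad N>0,
\]
in which $0<W'<1$. It cannot leave through $W=\mu y/2$, where $W'=1>\mu/2$. It cannot leave through $N=0$, where $dN/dy=2W/y^2>0$. Hence $W\to1$ at some $y_*\le2/\mu$, and $N\ge0$ in the limit forces $y_*=2/\mu$. We obtain a solution $N_{\rm in}$ of \eqref{N} on $0<\xi<1$. It depends continuously on $\nu\in[7,8]$ and satisfies $0<R_1<1$.

\begin{lemma}\label{shoot}
There is $\nu\in(7,8)$ such that $N_{\rm in}=N_{\rm an}$ for small $\xi>0$.
\end{lemma}

\begin{proof}
The remainders below are those of $N_{\rm in}$, and all constants are independent of $\nu$. Since $\nu c_1-R_1>0.29$, equation \eqref{R1} shows that $\xi^{-1/4}|R_1-c_1|$ is increasing wherever $|R_1-c_1|\ge C\xi$, for $C$ large. Hence $R_1-c_1=O(\xi^{1/4})$. For small $\xi$ the ratio $(\nu c_1-R_1)/R_1$ is then close to $\nu-1\ge6$. The same argument with $\xi^{-2}$ in place of $\xi^{-1/4}$ gives $R_1=c_1+O(\xi)$.

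On a fixed small interval $(0,\xi_0]$, equation \eqref{R} therefore takes the form
\[
\xi R_j'=(\nu-j+\xi p_j)R_j-s_j,\qquad|p_j|\le C,\qquad s_j=\frac{\Sigma_j}{4(1-\xi)R_1}.
\]
With $I_j=\xi^{j-\nu}\exp(-\int_0^\xi p_j)$ this becomes
\begin{equation}\label{int}
(I_jR_j)'=-I_js_j/\xi.
\end{equation}
Integrating from $\xi_0$ toward $0$, we see inductively that $R_2,\dots,R_6$ are uniformly bounded and that $|R_7|\le C/(\nu-7)$. By \eqref{Sig}, $\Sigma_8$ is affine in the pair $(c_7,R_7)$, so $|s_8|\le C/(\nu-7)$. For $\nu\in(7,8)$ and any $\xi_1\in(0,\xi_0]$ we can thus define
\[
\Xi(\nu):=\lim_{\xi\to0}I_8R_8=I_8(\xi_1)R_8(\xi_1)+\int_0^{\xi_1}I_8s_8\,\frac{d\xi}\xi.
\]
By dominated convergence, $\Xi$ is continuous on $(7,8)$.

As $\nu\to7$, $(\nu-7)c_7$ has a positive limit by Lemma \ref{coef}, and $R_7(\xi_1)$ stays bounded. Since $\xi_1R_8(\xi_1)=R_7(\xi_1)-c_7$, we obtain
\[
\limsup_{\nu\to7}\,(\nu-7)\Xi(\nu)\le-c+C\xi_1,
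\]
where $c>0$ and $C$ do not depend on $\xi_1$. The right side is negative for small $\xi_1$.

For $\nu\ge7.5$, \eqref{int} gives $|R_8|\le C\xi^{-1/2}|\log\xi|$. Then $R_i=c_i+O(\xi^{1/3})$ for $i\le7$, and $s_8=\Sigma_8^0/(4c_1)+O(\xi^{1/3})$. Consequently
\[
\Xi(\nu)=\frac{\Sigma_8^0}{4c_1(8-\nu)}+O(1)\to+\infty\qquad\text{as }\nu\to8.
\]

So $\Xi$ vanishes at some $\nu\in(7,8)$. For this $\nu$, integration of \eqref{int} from $0$ shows that $R_8$ is bounded. Hence $Z=N_{\rm in}-N_{\rm an}=O(\xi^8)$. On the other hand, \eqref{N} implies $\xi Z'=(\nu+O(\xi))Z$, so either $Z\equiv0$ or $|Z|\approx\xi^\nu$. Since $\nu<8$, we conclude that $Z\equiv0$.
\end{proof}

Fix this $\nu$. Near $W=1$, the function $y=2W/(\mu+\xi-N_{\rm an}(\xi))$ is analytic in $W$, with derivative $1/c_1$ at $W=1$. Thus $W$ extends analytically across the sonic point as a solution of \eqref{W}.

\subsection{Beyond the sonic point}
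We must show that $W$ keeps increasing. The next lemma provides a barrier.

\begin{lemma}\label{barrier}
Equation \eqref{N} has a solution $N_*$ on $[-\mu,0)$ whose remainders $R_1,\dots,R_8$ are all positive.
\end{lemma}

\begin{proof}
At $\xi=-\mu$ and $N=0$, equation \eqref{N} holds for any value of $N'$, and hence so does \eqref{R}. At this point it reads
\[
4\nu c_1R_j=\sum_{a=1}^{j-2}H_aR_{j-a}+e_j,\qquad e_2=\mu,\quad e_3=1.
\]
Therefore $R_2=c_1/\mu>c_1$, and $R_3,\dots,R_8>0$ by induction. These strict inequalities persist if $R_1(-\mu)$ is positive and small. Let $N_*$ be the solution with such an initial value, continued to the right. Write $x=-\xi\in(0,\mu]$.

The solution cannot reach $N=0$ in $(-\mu,0)$, since there $2(1-\xi)(N^2)'=x(\mu-x)^2+O(|N|)$. So $R_1>0$.

Suppose that $R_2$ first reaches $c_1$ at some point. There the right side of \eqref{R} with $j=2$ is at most
\[
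\mu^2-(8+6x+x^2)c_1R_1+(2+x)c_1R_1-2\mu+x<\mu^2-\mu<0.
\]
As $\xi<0$, this gives $R_2'>0$, which is impossible at a first contact from above. Hence $R_2>c_1$, and so $0<R_1<c_1(1-x)$. In particular $N_*$ exists on all of $[-\mu,0)$, and $(4j-6-\xi)R_1\le(4j-6)c_1$.

Let $3\le j\le8$, and assume that the lower remainders are positive. At a first zero of $R_j$ we have $R_{j-1}=c_{j-1}$. By \eqref{Sig},
\begin{align*}
\Sigma_3&\ge(H_1-6c_1)c_2+1-2c_1,\\
\Sigma_j&\ge\big(H_1-(4j-6)c_1\big)c_{j-1}+H_{j-2}c_1\qquad(j\ge4).
\end{align*}
These quantities are positive by Lemma \ref{coef}. For $j\le6$ we use $H_1>18c_1$, and for $j=7,8$ we use in addition $H_5\ge6c_6$ and $H_6\ge17c_7$. Then \eqref{R} gives $R_j'>0$ at the zero, again a contradiction.
\end{proof}

Since $c_8<0$ and the remainder $R_8$ of $N_*$ is positive, for small $\xi<0$ we have
\[
N_{\rm an}<\sum_{j=1}^7c_j\xi^j<N_*<0.
\]
Solutions of \eqref{N} cannot cross where $N\ne0$. The continuation of $W$ therefore satisfies $W'=N/\xi>N_*/\xi>0$ as long as $1<W^2\le1+\mu$. It follows that $W^2$ passes the value $1+\mu$ at a finite radius. From there on,
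\[
\frac{W^2-1-\mu}{W^2-1}<W'<1+\frac{2W}{y(W^2-1)}.
\]
Thus $W$ exists for all $y$, and $W\approx y$ at infinity. Consequently
\[
U'=\frac{\kappa+2U/y}{(y+U)^2-1}=O(y^{-2}),
\]
so $U$ is bounded and $W'\to1$. Differentiating this equation gives $U^{(j)}=O(y^{-1-j})$ for $j\ge1$. It also gives $\Phi'=-WU'=-\kappa/y+O(y^{-2})$, with the corresponding bounds for higher derivatives.

Near the origin, $U$ and $\Phi'$ are odd and analytic, so the profiles are smooth on $\R^3$. Finally, $W'$ is positive and continuous on $[0,\infty)$ and tends to $1$, so $\inf W'>0$. The eigenvalues of $I+\nabla U$ are $W'$ and $W/y$, and both are at least $\theta:=\inf W'$. This completes the proof of Proposition \ref{profile}. \qed

\end{document}
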